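\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newenvironment{pf}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sd}{\mathcal{S}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title{Local orders, Baues posets \\ and disconnected flip graphs in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Any two triangulations of a planar point set are connected by flips
\cite{Lawson}, while in dimensions $5$ and higher this can fail
\cite{SantosJAMS} \cite{SantosHilbert}. We settle the case of
dimension $4$. There are $240$ points in general position in $\R^4$
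whose flip graph is disconnected (Theorem~\ref{thm_flip}). The poset
of proper subdivisions of these points is also disconnected, so the
generalized Baues conjecture fails in dimension $4$
(Theorem~\ref{thm_baues}). The points are the vertices of two nested
$600$-cells. The obstruction also appears as an isolated point in
the fixed subposet of a group action, and it is shown to
survive when the symmetry is dropped. Among the consequences is that
flip graphs in $\R^4$ can have arbitrarily many components.
\end{abstract}

\section*{Introduction}

Bistellar flips are the elementary moves between triangulations of a
finite set $\A\subset\R^d$, and it is a basic question whether they
connect all of them. Lawson \cite{Lawson} showed that they do in the
plane. In every dimension they connect the coherent (regular)
triangulations, which are the vertices of the secondary polytope
\cite{GKZ}. A topological companion of this question is the
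\emph{generalized Baues conjecture} for triangulations, \cite{BKS}
\cite{Reiner}. It predicts that the poset of all proper subdivisions
of $\A$ is homotopy equivalent to the boundary of the secondary
polytope. Edelman and Reiner \cite{EdelmanReiner} proved it for
$d=2$.

Both statements fail in higher dimensions. Santos constructed
disconnected flip graphs in dimension $6$ \cite{SantosJAMS} and then
in dimension $5$ \cite{SantosHilbert}. His later example in general
position, which also disconnects the poset of subdivisions, has
dimension $6$ \cite{SantosICM}. For related counterexamples
concerning polytope projections and oriented matroids see
\cite{RambauZiegler} \cite{Liu} \cite{GuKnauer}. Dimensions $3$ and
$4$ are left open in \cite{DRS} and \cite{SantosICM}. The closest
result known to us in dimension $4$ is a family of arbitrarily large
triangulations with a bounded number of flips \cite{SantosFew}.

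In this paper we answer both questions in the negative for $d=4$,
with points in general position. A symmetric version of our example illustrates the principle that
\v{Z}ivaljevi\'c \cite{Zivaljevic} applied to graph complexes: by
Bredon's theorem, posets with a group action should be compared on
their fixed subposets. There it is used to establish equivalences,
and here we use it to rule one out. If $\A$ consists of two
orbits, only two proper coherent subdivisions are fixed
(Section~\ref{sec_fixed}). For two nested $600$-cells we exhibit a
third fixed subdivision and show that it is isolated
(Section~\ref{sec_isolated}). This alone refutes only the equivariant
form of the conjecture. To remove the symmetry we show that any
attempt to merge cells travels around a closed helix and so reaches
the fixed point of the action (Section~\ref{sec_which}).

Triangulating a cylinder by means of a locally acyclic orientation is
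an idea of Santos, who placed such a cylinder, built on the
$24$-cell, in the boundary of a $5$-dimensional prism
\cite{SantosHilbert}. Blocking moves by a twist goes back to
Sch\"onhardt \cite{Schonhardt}, and the helices of the $600$-cell are
classical \cite{Sadoc}. In $\R^4$ our cylinder lies in the interior
of the convex hull and has no supporting hyperplanes to protect it.
The new ingredient is to put each outer vertex almost on the
prolongation of an inner edge.

We follow the terminology of \cite{DRS}. The convex hull of a set $C$
is denoted by $[C]$. Topological statements about a poset refer to
its order complex, and $P^\Gamma$ is the subposet of elements of $P$
fixed by a group $\Gamma$. We identify $\R^4$ with the quaternions.
A simplex is often identified with its vertex set.

\section{Subdivisions and Baues posets}\label{sec_subdivisions}

Let $\A$ be a set of $n$ points affinely spanning $\R^d$.

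\begin{defn}
A \emph{subdivision} of $\A$ is a family $\Sd$ of affinely spanning
subsets of $\A$, called \emph{cells}, whose convex hulls cover $[\A]$
and meet properly. The last condition means that for $C,D\in\Sd$ the
set $\Phi=[C]\cap[D]$ is a face of both polytopes and
$C\cap\Phi=D\cap\Phi$. A \emph{triangulation} is a subdivision all of
whose cells have $d+1$ points. We write $\Sd\leq\Sd'$, and say that
$\Sd$ \emph{refines} $\Sd'$, if each cell of $\Sd$ is a subset of a
cell of $\Sd'$.
\end{defn}

\begin{defn}
The \emph{Baues poset} $\omega(\A)$ consists of all \emph{proper}
subdivisions, i.e.\ those different from $\{\A\}$. Its subposet
$\omega_{coh}(\A)$ consists of the proper subdivisions induced by the
lower convex hull of a lifting $h:\A\to\R$. Two triangulations differ
by a \emph{flip} if they are the only strict refinements of some
subdivision. The resulting graph on the triangulations is the
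\emph{flip graph} of $\A$.
\end{defn}

Each cell of the subdivision that defines a flip has at most $d+2$
points, \cite{DRS} Section~2.4. The poset $\omega_{coh}(\A)$ is the
face poset of the boundary of the secondary polytope, a sphere of
dimension $n-d-2$, and the edges of this polytope are flips,
\cite{GKZ} Chapter~7. We also need the following standard criterion,
\cite{DRS} Section~4.5.

\begin{prop}\label{prop_criterion}
Let $\mathcal T$ be a family of $d$-simplices with vertices in $\A$.
Suppose that each facet of a member of $\mathcal T$ either lies in
$\partial[\A]$ or is a facet of exactly one other member, lying on
its opposite side. If some generic point of $[\A]$ is covered exactly
once, then $\mathcal T$ is a triangulation.
\end{prop}

\begin{lemma}\label{lema_swallow}
Suppose that $\Sd\leq\Sd'$, $D\in\Sd$ and $C\in\Sd'$. If $[D]$ meets
$\inte[C]$, then $D\subseteq C$.
\end{lemma}

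\begin{pf}
The interiors of $[D]$ and $[C]$ intersect. The set $D$ lies in some
cell of $\Sd'$, and distinct cells have disjoint interiors.
\end{pf}

\section{Fixed subposets and local orders}\label{sec_fixed}

We recall Bredon's theorem, \cite{Bredon} Chapter~II, in the form in
which it applies to posets, cf.\ \cite{Zivaljevic}.

\begin{thm}\label{thm_bredon}
Let $\Gamma$ be a finite group. An equivariant monotone map $P\to P'$
of finite $\Gamma$-posets is a $\Gamma$-homotopy equivalence if and
only if $P^H\to (P')^H$ is a homotopy equivalence for each subgroup
$H\leq\Gamma$.
\end{thm}

For the inclusion $\omega_{coh}(\A)\subseteq\omega(\A)$ this test is
most restrictive when there are few orbits.

\begin{prop}\label{prop_two}
Suppose that a finite group $\Gamma$ acts linearly on $\R^d$ and that
$\A=V\cup V'$ is a union of two orbits. Each element of
$\omega_{coh}(\A)^\Gamma$ is induced by one of the two liftings
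$\pm 1_{V'}$, where $1_{V'}$ is the indicator function of $V'$.
\end{prop}

\begin{pf}
The liftings inducing a given subdivision form a convex cone. If the
subdivision is fixed, we can average over $\Gamma$ and obtain a
lifting of the form $\alpha+\beta 1_{V'}$. Here $\beta\neq0$, since
the subdivision is proper.
\end{pf}

\medskip
Our third fixed subdivision will come from the triangulated cylinder
that underlies the Order Homotopy Theorem for posets. Its
construction requires an order only on each simplex.

\begin{defn}\label{def_cylinder}
Let $Q\subset\R^4$ be a simplicial $4$-polytope with vertex set $V$.
A \emph{local order} is an orientation of the edges of $Q$ which is
transitive on each facet. We write each facet as
$F=(v_0,v_1,v_2,v_3)$, where $v_i\to v_j$ for $i<j$. Given a second
copy $V'=\{v'\mid v\in V\}$ of $V$, the associated \emph{cylinder}
$\Sigma$ is the family of simplices
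\[
\sigma_k(F)=\{v_0',\ldots,v_k',v_k,\ldots,v_3\},\qquad
0\leq k\leq 3,
\]
where $F$ ranges over the facets of $Q$. A \emph{wall} of
$\sigma_k(F)$ is a facet of this simplex which contains both $v_k$
and $v_k'$.
\end{defn}

Each wall is shared with exactly one other simplex of $\Sigma$, and
that simplex lies over a facet of $Q$ adjacent to $F$. The remaining
two facets of $\sigma_k(F)$ are shared with $\sigma_{k-1}(F)$ and
$\sigma_{k+1}(F)$, except that $\sigma_0(F)$ has the facet $F$ and
$\sigma_3(F)$ has the facet $F'=\{v_0',\ldots,v_3'\}$.

If $0\in\inte Q$, the \emph{radial placement} $v'=(1+\varepsilon)v$
realizes $\Sigma$ as a triangulation of
$(1+\varepsilon)Q\setminus\inte Q$. Indeed, the part of this shell
over $F$ is projectively a prism, and it receives the usual staircase
triangulation.

\section{A local order on the $600$-cell}\label{sec_600}

From now on $V$ is the binary icosahedral group of $120$ unit
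quaternions and $Q=[V]$ is the regular $600$-cell. Put
$\tau=(1+\sqrt5)/2$ and $c=1/\tau=0.618\ldots$, so that $c^2+c=1$. We
use the following classical facts, \cite{Coxeter} \cite{DuVal}.

\begin{itemize}
\item Left and right multiplications by elements of $V$ are
symmetries of $Q$.
\item Two vertices are adjacent if and only if their inner product is
$\tau/2=\cos 36^\circ$. The $600$ facets of $Q$ are the sets of four
pairwise adjacent vertices.
\item The imaginary parts of the twelve neighbors of $1$ form a
regular icosahedron. Its edges correspond to the edges of $Q$ between
these neighbors.
\end{itemize}

Fix a neighbor $g$ of $1$, and note that $g^5=-1$. Let $N$ be the
pentagon of common neighbors of $1$ and $g$, and put $S=N\cup\{g\}$.
Inversion acts on the icosahedron as the antipodal map, so $S$
contains exactly one of $s,s^{-1}$ for each neighbor $s$ of $1$.
Consequently the rule
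\[
v\to vs \qquad (v\in V,\ s\in S)
\]
gives each edge of $Q$ exactly one direction. We call $s$ the
\emph{label} of this edge. Left multiplications preserve directions
and labels.

\begin{prop}\label{prop_order}
This orientation is a local order. In each facet $(v_0,v_1,v_2,v_3)$
we have $v_3=v_0g$, and the other five edges have labels in $N$. Each
edge $u\to v$ lies in a facet whose first vertex is $u$.
\end{prop}

\begin{pf}
Let $a\in N$. Then $a^{-1}g$ is adjacent to $1$, since $g$ is
adjacent to $a$. It is also adjacent to $g$, since $a^{-1}$ is
adjacent to $1$. Hence $1\to a\to g$, and both labels are in $N$.

Conjugation by $g$ preserves $S$, hence the orientation, and it
rotates the pentagon $N$ through $72^\circ$. The pentagon is
therefore a directed cycle $a_0\to a_1\to\cdots\to a_4\to a_0$. If
one of its edges had label $g$, then all five would. This would give
$a_0=a_0g^5=-a_0$, which is absurd.

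It follows that the five facets on the edge $1\to g$ are ordered as
$(1,a_i,a_{i+1},g)$, and that each has just one edge with label $g$.
Their left translates are therefore $120\cdot5=600$ distinct facets,
which is all of them. The last assertion holds because each $s\in S$
belongs to one of these five facets.
\end{pf}

\begin{lemma}\label{lema_helix}
Extend a facet $F=(v_0,v_1,v_2,v_3)$ to a sequence
$(v_i)_{i\in\mathbb Z}$ by the rule $v_{i+3}=v_ig$. Then
$v_{i+15}=-v_i$, any four consecutive terms form a facet listed in
its local order, and
\begin{equation}\label{eqn_rec}
v_{i+4}=c\,(v_{i+1}+v_{i+2}+v_{i+3})-v_i .
\end{equation}
\end{lemma}

\begin{pf}
The first claim follows from $g^5=-1$. In particular the sequence is
periodic, so it suffices to carry out the step from $F$ to
$(v_1,v_2,v_3,v_4)$.

The vertex $v_4=v_1g$ is adjacent to $v_1$ and to $v_3=v_0g$. It is
adjacent to $v_2$ because the edge $v_1\to v_2$ has its label in $N$.
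So $\{v_1,v_2,v_3,v_4\}$ is a facet. By Proposition~\ref{prop_order}
its first vertex is $v_1$ and its last vertex is $v_4$.

Since $v_0\to v_1\to v_4$, the vector $v_4-v_0$ is nonzero. It is
orthogonal to $v_1,v_2,v_3$ and to $v_4+v_0$. Hence $v_4+v_0$ lies in
the span of $v_1,v_2,v_3$, and its inner product with each of them is
$\tau$. As $c(1+\tau)=\tau$, this proves (\ref{eqn_rec}).
\end{pf}

\medskip
We call $H(F)=\{v_i\mid i\in\mathbb Z\}$ the \emph{helix} of $F$. Let
$\xi_0,\ldots,\xi_3$ be the linear coordinates with respect to the
basis $v_0,\ldots,v_3$, and put $\lambda_F=\xi_0+\xi_1+\xi_2+\xi_3$.
Then $\lambda_F=1$ on $[F]$ and $\lambda_F<1$ on the rest of $Q$. In
these coordinates (\ref{eqn_rec}) gives
\begin{equation}\label{eqn_coord}
v_4=(-1,c,c,c),\qquad v_5=(-c,-c,1,1),\qquad v_6=(-1,0,0,1+c).
\end{equation}

\section{The twisted cylinder}\label{sec_twisted}

Given $\delta,\varepsilon>0$, we place the second copy of $V$ by the
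formulas
\begin{equation}\label{eqn_place}
v'=v-\varepsilon\,y(v),\qquad y(v)=vg-(1+\delta)v .
\end{equation}
Thus $V'=Vq$, where $q=1+\varepsilon(1+\delta-g)$, and $[V']=Qq$ is
again a regular $600$-cell. For small $\delta$ the point $v'$ is
almost on the line through $vg$ and $v$. We also allow a finite,
possibly empty, set $W\subset\inte Q$ of extra points, and we put
\[
\A=V\cup W\cup V'.
\]

For a facet $F$ write $y_k=y(v_k)$ and $D_k=-\lambda_F(y_k)$. By
(\ref{eqn_coord}),
\begin{equation}\label{eqn_table}
\begin{array}{ll}
y_0=(-1-\delta,\ 0,\ 0,\ 1), & \quad D_0=\delta,\\[2pt]
y_1=(-1,\ c-1-\delta,\ c,\ c), & \quad D_1=2-3c+\delta,\\[2pt]
y_2=(-c,\ -c,\ -\delta,\ 1), & \quad D_2=2c-1+\delta,\\[2pt]
y_3=(-1,\ 0,\ 0,\ c-\delta), & \quad D_3=1-c+\delta .
\end{array}
\end{equation}
In particular $0<D_0<D_1<D_2<D_3$.

\begin{prop}\label{prop_props}
For each $\delta>0$ and all sufficiently small $\varepsilon>0$ the
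following statements hold, where $F=(v_0,v_1,v_2,v_3)$ is an
arbitrary facet.
\begin{itemize}
\item[{\rm (P1)}] $[V]\subset\inte[V']$, and $\Sigma$ triangulates
$[V']\setminus\inte[V]$.
\item[{\rm (P2)}] For $k=0,1,2$, some wall of $\sigma_k(F)$ spans a
hyperplane which strictly separates $v_{k+1}'$ from the remaining
vertex of $\sigma_k(F)$.
\item[{\rm (P3)}] If $\sigma,\rho\in\Sigma$ share a wall, then
$[\sigma\cup\rho]$ meets $\inte[V]$.
\item[{\rm (P4)}] $v_0\in\inte[H(F)\cup\{v_0'\}]$.
\end{itemize}
If $\delta$ is sufficiently small, depending only on $W$, then in
addition:
\begin{itemize}
\item[{\rm (P5)}] For each $x\in(V\cup W)\setminus F$, the
barycentric coordinates of $x$ with respect to $\sigma_0(F)$ at the
vertices $v_0'$ and $v_3$ are both negative.
\end{itemize}
These properties persist under all sufficiently small perturbations
of the points of $\A$.
\end{prop}

\begin{pf}
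(P1) We have $q^{-1}=1+\varepsilon y(1)+O(\varepsilon^2)$. By
(\ref{eqn_table}), $\lambda_F(y(1))<0$ for each facet $F$ containing
$1$. So $q^{-1}\in\inte Q$ for small $\varepsilon$. Then
$Vq^{-1}\subset\inte Q$, i.e.\ $V\subset\inte(Qq)$.

Use the origin as an auxiliary point, and add to $\Sigma$ the cones
$\{0\}\cup F$. In the signed volume of $\sigma_k(F)$ we can factor
$\varepsilon$ out of the edge vector $v_k'-v_k=-\varepsilon y_k$. As
$\varepsilon\to0$, the remaining factor tends to $D_k$ times the
corresponding nonzero limit for the radial placement. Since $D_k>0$,
all simplices are oriented as in the radial placement. Hence any two
that share a facet lie on its opposite sides. The unshared facets are
the facets of $[V']$, and a generic point near the origin is covered
once. Proposition~\ref{prop_criterion} now applies, and removing the
cones gives (P1).

\smallskip
(P2) For $k=0,1,2$ put $j=2,0,1$ respectively, so that
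$j\notin\{k,k+1\}$. We claim that
\begin{equation}\label{eqn_ineq}
\frac{\xi_j(y_k)}{D_k}<\frac{\xi_j(y_{k+1})}{D_{k+1}} .
\end{equation}
By (\ref{eqn_table}) the three cases read
\[
0<\frac{c}{D_1},\qquad -\frac{1}{D_1}<-\frac{c}{D_2},\qquad
-\frac{c}{D_2}<0 .
\]
The middle one holds because $D_1<D_2$ and $c<1$.

Exactly one of $v_j,v_j'$ is a vertex of $\sigma_k(F)$. Let
$\mu_\varepsilon$ be the barycentric coordinate function of that
vertex. It vanishes on the opposite wall, which contains $v_k$,
$v_k'$ and $v_{k+1}$. It is determined by its values at four points,
which tend to $v_0,\ldots,v_3$, and by the vanishing of its linear
part on $y_k$. Since $y_k$ is not parallel to $[F]$, the function
$\mu_\varepsilon$ converges, as $\varepsilon\to0$, to
\[
\mu_0(x)=\xi_j(x)+\frac{\xi_j(y_k)}{D_k}\,(\lambda_F(x)-1).
\]
By (\ref{eqn_ineq}) the linear part of $\mu_0$ is positive on
$y_{k+1}$. The same holds for $\mu_\varepsilon$ if $\varepsilon$ is
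small. Since $\mu_\varepsilon(v_{k+1})=0$ and
$v_{k+1}'=v_{k+1}-\varepsilon y_{k+1}$, we conclude that
$\mu_\varepsilon(v_{k+1}')<0$.

\smallskip
(P3) The two simplices lie over two adjacent facets of $Q$. The five
vertices of these facets lie in no common facet, so their barycenter
is in $\inte Q$. For each of these vertices $v$, the set
$\sigma\cup\rho$ contains $v$ or $v'$. Hence $[\sigma\cup\rho]$
contains a point within $O(\varepsilon)$ of the barycenter.

\smallskip
(P4) The helix contains $\pm v_0,\ldots,\pm v_3$, so
$0\in\inte[H(F)]$. By (\ref{eqn_place}),
\begin{equation}\label{eqn_convex}
(1+\varepsilon+\varepsilon\delta)\,v_0
 =v_0'+\varepsilon v_3+\varepsilon\delta\cdot 0 .
\end{equation}
This expresses $v_0$ as a convex combination in which the interior
point $0$ has positive weight.

\smallskip
(P5) By (\ref{eqn_convex}) the two coordinates are
\[
\frac{\lambda_F(x)-1}{\varepsilon\delta}
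\qquad\text{and}\qquad
\xi_3(x)-\frac{1-\lambda_F(x)}{\delta}.
\]
There are finitely many pairs $(F,x)$, and $\lambda_F(x)<1$ for each
of them. So both numbers are negative once $\delta$ is small.

\smallskip
Finally, both polytopes are simplicial, so they keep their facets
under a small perturbation, and $W$ stays inside $[V]$. The
hypotheses of Proposition~\ref{prop_criterion} and the properties
(P2)--(P5) are open conditions.
\end{pf}

\medskip
After a perturbation, the local order, the helices and $\Sigma$ are
carried along by the labels of the points.

By (P1), a simplex of $\Sigma$ contains no point of $\A$ other than
its vertices, and the same is true of a facet of $[V]$. This has two
consequences. A refinement of a subdivision containing $\Sigma$ again
contains $\Sigma$. Also, the map
\begin{equation}\label{eqn_iso}
\mathcal R\longmapsto\Sigma\cup\mathcal R
\end{equation}
is an order isomorphism from the poset of all subdivisions of
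$V\cup W$ onto the poset of subdivisions of $\A$ containing $\Sigma$.

\section{An isolated fixed point}\label{sec_isolated}

In the next two lemmas we assume (P1)--(P4). Let $\Sd\leq\Sd'$ be
subdivisions of $\A$ with $\Sigma\subseteq\Sd$.

\begin{defn}
A cell $C\in\Sd'$ \emph{absorbs} a facet $F$ of $[V]$ if $[F]$ meets
$\inte[C]$.
\end{defn}

In this case, by Lemma~\ref{lema_swallow}, $C$ contains both cells of
$\Sd$ adjacent to $F$. These are $\sigma_0(F)$ and a cell contained
in $V\cup W$.

\begin{lemma}\label{lema_absorb}
If $\Sigma\not\subseteq\Sd'$, then some cell of $\Sd'$ absorbs a
facet.
\end{lemma}

\begin{pf}
Choose $\sigma\in\Sigma\setminus\Sd'$, and let $C\in\Sd'$ contain
$\sigma$. Then $[C]$ strictly contains $[\sigma]$, so $\inte[C]$
meets some facet of $[\sigma]$. This facet does not lie in
$\partial[V']$. If it is a facet of $[V]$, we are done.

Otherwise we claim that $\inte[C]$ meets a wall. The only case to
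consider is that the facet in question is common to $\sigma_k(F)$ and
$\sigma_{k+1}(F)$ for some $F$ and $k$. Then $C$ contains both
simplices by Lemma~\ref{lema_swallow}, and in particular
$v_{k+1}'\in C$. By (P2), $C$ contains a wall of $\sigma_k(F)$
together with points strictly on both sides of it. The relative
interior of this wall lies in $\inte[C]$, which proves the claim.

By Lemma~\ref{lema_swallow}, $C$ contains both simplices on that
wall. So $\inte[C]$ meets $\inte[V]$ by (P3). It also meets the
complement of $[V]$. Being connected, it meets $\partial[V]$.
\end{pf}

\begin{lemma}\label{lema_spread}
Suppose that $C\in\Sd'$ absorbs at least one facet, and that
$H(F)\subseteq C$ for each facet $F$ absorbed by $C$. Then
$V\cup V'\subseteq C$.
\end{lemma}

\begin{pf}
Let $U=V\cap\inte[C]$. If $C$ absorbs $F$, then $C$ contains $H(F)$
and $v_0'$. So the first vertex of $F$ is in $U$, by (P4). In
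particular $U\neq\emptyset$.

If $v\in U$, then $C$ absorbs each facet containing $v$. By the last
assertion of Proposition~\ref{prop_order}, it follows that $u\in U$
whenever $u\to v$. In terms of the group $V$ this says that
$Us^{-1}\subseteq U$ for all $s\in S$. The graph of $Q$ is connected,
so $S$ generates the finite group $V$. Therefore $U=V$.

Each simplex of $\Sigma$ has a vertex in $V$, so it is contained in
$C$ by Lemma~\ref{lema_swallow}. These simplices use all points of
$V\cup V'$.
\end{pf}

\medskip
Now let $W=\emptyset$, and let $\A$ be unperturbed. The group
$\Gamma=V$ acts on $\A$ by left multiplication, with two orbits. It
fixes the subdivision
\[
\Sd_0=\Sigma\cup\{V\}.
\]

\begin{thm}\label{thm_fixed}
For each $\delta>0$ and all sufficiently small $\varepsilon$, the
subdivision $\Sd_0$ is not coherent and is an isolated point of
$\omega(\A)^\Gamma$. Consequently the inclusion
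$\omega_{coh}(\A)\subseteq\omega(\A)$ is not a $\Gamma$-homotopy
equivalence.
\end{thm}

\begin{pf}
By Proposition~\ref{prop_two} there are two liftings to exclude. The
lifting $-1_{V'}$ induces $\{V'\}$. The lifting $1_{V'}$ agrees on
$\sigma_0(F)$ with the affine function
$(\lambda_F-1)/(\varepsilon\delta)$. The value of this function at
$v_1'$ is $D_1/\delta>1$, so $\sigma_0(F)$ is not a cell of the lower
hull. Hence $\Sd_0$ is not coherent.

A fixed refinement of $\Sd_0$ comes from a fixed subdivision of $V$.
The face of this subdivision having the origin in its relative
interior is $\Gamma$-invariant, so it uses all of $V$. Thus $\Sd_0$
has no strict fixed refinement.

If $\Sd'>\Sd_0$, then $\Sigma\not\subseteq\Sd'$ by (\ref{eqn_iso}).
By Lemma~\ref{lema_absorb} some $C\in\Sd'$ absorbs a facet. Then $C$
contains the cell $V$, and so all helices. By
Lemma~\ref{lema_spread} we have $\Sd'=\{\A\}$, which is not proper.
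So $\Sd_0$ is isolated, and the last statement follows from
Theorem~\ref{thm_bredon} with $H=\Gamma$.
\end{pf}

\section{Which subdivisions coarsen the cylinder?}\label{sec_which}

In the proof of Theorem~\ref{thm_fixed}, an absorbing cell contained
all helices because the inner polytope was a single cell. Without
symmetry the inner polytope may be subdivided arbitrarily. Property
(P5) makes up for this.

\begin{thm}\label{thm_rigid}
Assume {\rm (P1)--(P5)}. Let $\Sd\leq\Sd'$ be subdivisions of $\A$
with $\Sigma\subseteq\Sd$. Then either $\Sigma\subseteq\Sd'$, or
$\Sd'$ consists of a single cell, which contains $V\cup V'$.
\end{thm}

\begin{pf}
Suppose that $\Sigma\not\subseteq\Sd'$. By Lemma~\ref{lema_absorb}
some $C\in\Sd'$ absorbs a facet. Let $F=(v_0,v_1,v_2,v_3)$ be any
facet absorbed by $C$. Then $C$ contains $\sigma_0(F)$ and a point
$x\in(V\cup W)\setminus F$.

We claim that no supporting hyperplane of $[C]$ contains
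$v_0,v_1,v_2$. Let $\mu$ be an affine function which is nonnegative
on $C$ and vanishes at these three points. By (P5) there are
$\alpha,\beta<0$ such that
\[
0\leq\mu(x)=\alpha\,\mu(v_0')+\beta\,\mu(v_3).
\]
Hence $\mu(v_0')=\mu(v_3)=0$. So $\mu$ vanishes on the $4$-simplex
$\sigma_0(F)$, and $\mu$ is identically zero. This proves the claim.

It follows that the relative interior of the triangle $[v_0,v_1,v_2]$
lies in $\inte[C]$. Therefore $C$ absorbs the preceding facet
$(v_{-1},v_0,v_1,v_2)$ of the helix. By induction and periodicity, it
absorbs all the facets $(v_i,v_{i+1},v_{i+2},v_{i+3})$. In particular
$H(F)\subseteq C$.

Lemma~\ref{lema_spread} now gives $V\cup V'\subseteq C$. So
$[C]=[\A]$, and $C$ is the only cell.
\end{pf}

\section{Applications to Baues posets and flip graphs}
\label{sec_applications}

The properties (P1)--(P5) are open. Hence the configurations
satisfying them include configurations in general position with
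rational coordinates.

\begin{thm}\label{thm_baues}
There is a set $\A$ of $240$ points in general position in $\R^4$
such that $\omega(\A)$ is disconnected. In particular $\omega(\A)$ is
not homotopy equivalent to $\omega_{coh}(\A)\cong S^{234}$, and the
generalized Baues conjecture fails in dimension $4$.
\end{thm}

\begin{pf}
Take $W=\emptyset$, and let $\A$ be in general position and satisfy
(P1)--(P5). Let $\mathcal U\subseteq\omega(\A)$ be the set of
subdivisions containing $\Sigma$. It is closed under refinement. By
Theorem~\ref{thm_rigid} it is also closed under coarsening within
$\omega(\A)$, because the only cell containing $V\cup V'$ is $\A$
itself. By (\ref{eqn_iso}) it has the greatest element $\Sd_0$. So
$\mathcal U$ is a contractible connected component of $\omega(\A)$.
The proper subdivision $\{V'\}$ does not belong to it.
\end{pf}

\begin{thm}\label{thm_flip}
Assume {\rm (P1)--(P5)}. The triangulations of $\A$ containing
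$\Sigma$ form a nonempty union of components of the flip graph. This
union is isomorphic to the flip graph of $V\cup W$, and it contains
no coherent triangulation. In particular, there are $240$ points in
general position in $\R^4$ whose flip graph is disconnected.
\end{thm}

\begin{pf}
Let $\mathcal T$ be a triangulation containing $\Sigma$, and let
$\Sd'>\mathcal T$ define a flip. The cells of $\Sd'$ have at most six
points, so the second alternative of Theorem~\ref{thm_rigid} is
impossible. Hence $\Sd'$ and both of its strict refinements contain
$\Sigma$. The isomorphism (\ref{eqn_iso}) identifies these flips with
the flips of $V\cup W$.

The coherent triangulations of $\A$ are connected by flips. One of
them uses only the points of $V'$, so it does not contain $\Sigma$.
Therefore none of them does. For the last statement take
$W=\emptyset$.
\end{pf}

\medskip
When $W=\emptyset$, a triangulation containing $\Sigma$ uses all
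$240$ points. No sequence of flips takes it to a Delaunay
triangulation, even if points may be removed and reinserted on the
way.

\begin{cor}
For each $m\geq1$ there is a set of $120\,m$ points in general
position in $\R^4$ whose flip graph has at least $m$ components.
\end{cor}

\begin{pf}
Put $\A_1=V$. Suppose that $\A_m$ has been constructed, and that it
consists of the vertices of a right multiple of $Q$ together with
interior points. After a right multiplication we can write
$\A_m=V\cup W$. Choose $\delta$ and $\varepsilon$ as in
Proposition~\ref{prop_props}, and put $\A_{m+1}=V\cup W\cup V'$. By
Theorem~\ref{thm_flip} the number of components increases at each
step. Only finitely many open conditions are involved, so the final
configuration can be perturbed into general position.
\end{pf}

\begin{cor}
For each $d\geq4$ there is a point set spanning $\R^d$ whose Baues
poset and flip graph are both disconnected.
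\end{cor}

\begin{pf}
Take iterated pyramids over the set from Theorem~\ref{thm_baues}.
Each cell of a subdivision of a pyramid contains the apex, so neither
the poset nor the graph changes.
\end{pf}

\begin{rem}
{\rm Dimension $3$ is the only remaining case of both questions, and
we do not settle it. In our local order each edge $u\to v$ belongs to
a triangle $u\to w\to v$, which is what keeps that edge from being
reversed. A triangle serves only one of its edges in this way, and a
triangulated $2$-sphere has more edges than triangles. So the
cylinder used here has no direct analogue in $\R^3$.}
\end{rem}

\end{document}
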